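# Bounded weak solutions of the relativistic Vlasov–Maxwell system are renormalized: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** The main theorem of Bardos, Besse and Nguyen states that a DiPerna–Lions weak solution of the relativistic Vlasov–Maxwell system is renormalized and conserves all entropies, provided that the density and the fields satisfy an Onsager-type regularity condition. We give a short proof, which shows that the regularity condition can be dropped. The proof consists of one vector identity and one commutator computation. It uses no fractional spaces and no balancing of exponents.

## 1. Introduction

### Setting

Fix $0<T<\infty$. For $z=(x,\xi)\in\mathbb R^3\times\mathbb R^3$ put
$$
\gamma=\sqrt{1+|\xi|^2},\qquad v=\xi/\gamma,\qquad F(t,x,\xi)=E(t,x)+v\times B(t,x),
$$
$$
S=\partial_t+v\cdot\nabla_x,\qquad D=S+F\cdot\nabla_\xi .
$$
The map $\xi\mapsto v$ is $1$-Lipschitz, and the vector field $b=(v,F)$ is divergence-free in $z$. The relativistic Vlasov–Maxwell system consists of $Df=0$ and
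$$
\partial_tE-\nabla\times B=-j,\qquad \partial_tB+\nabla\times E=0,\qquad \nabla\cdot E=\rho,\qquad \nabla\cdot B=0, \tag{1}
$$
where $\rho=\int f\,d\xi$ and $j=\int vf\,d\xi$.

A *bounded solution* of $Df=0$ is a bounded measurable function on $[0,T)\times\mathbb R^6$ such that
$$
\Big[\int f\psi\,dz\Big]_{t=0}^{t=\tau}=\int_0^\tau\!\!\int f\,D\psi\,dz\,dt
\qquad\text{for all }\tau\in(0,T),\ \psi\in C_c^\infty([0,\tau]\times\mathbb R^6). \tag{2}
$$
Equivalently, $f$ is a bounded distributional solution that is weakly continuous in time. The weak solutions of DiPerna and Lions [7], as recalled in [2, Theorem 1], are bounded solutions with $f\ge0$ and $\gamma f\in L^\infty(0,T;L^1(\mathbb R^6))$. They satisfy (1) in distributions, with
$$
E,B\in L^\infty(0,T;L^2(\mathbb R^3)),\qquad \rho,j\in L^\infty(0,T;L^{4/3}(\mathbb R^3)). \tag{3}
$$

### Previous results

The renormalization theory of DiPerna–Lions [8], Bouchut [3] and Ambrosio [1] requires a full derivative of $b$, which (3) does not provide.

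The main theorem of Bardos, Besse and Nguyen [2, Theorem 2] concerns DiPerna–Lions solutions that also satisfy
$$
\begin{gathered}
f\in L^\infty(0,T;W^{\alpha,p}(\mathbb R^6)),\qquad E,B\in L^\infty(0,T;W^{\beta,q}(\mathbb R^3)),\\
0<\alpha,\beta<1,\qquad \tfrac1p+\tfrac1q\le1,\qquad \alpha\beta+\beta+3\alpha-1>0 .
\end{gathered} \tag{4}
$$
It asserts the renormalization property (5) below for every $\mathcal H\in C^1(\mathbb R^+;\mathbb R^+)$. For nondecreasing superlinear $\mathcal H$ and uniformly integrable $f$, it also asserts the conservation laws (6) and (7), the latter between positive times.

Eyink [9] had obtained the same exponents by coarse-graining in the manner of Constantin–E–Titi [6], with integrability $p=q\ge3$. Nguyen and Tran [13] extended the statement of [2] to the endpoint $\alpha\beta+\beta+3\alpha-1=0$. Two related results need no extra regularity. Rein [14] proved conservation of charge. Jabin and Masmoudi [11] proved well-posedness of the linear Vlasov equation in *source-free* wave fields with data in $L^1\cap L^2$, by a detailed analysis of cancellations along trajectories.

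### The result

**Theorem.** *Let $E,B,\rho,j$ satisfy (1) and (3). Let $f$ be a bounded solution of $Df=0$, and let $\mathcal H\in C^1(\mathbb R)$.*

**(a)** *$\mathcal H(f)$ is a bounded solution. In particular,*
$$
\partial_t\mathcal H(f)+\nabla_x\cdot\big(v\mathcal H(f)\big)+\nabla_\xi\cdot\big(F\mathcal H(f)\big)=0\quad\text{in }\mathcal D'((0,T)\times\mathbb R^6). \tag{5}
$$

**(b)** *Suppose also that $\gamma f\in L^\infty(0,T;L^1(\mathbb R^6))$ and $\mathcal H(0)=0$. Then, in $\mathcal D'((0,T)\times\mathbb R^3)$,*
$$
\partial_t\!\int\!\mathcal H(f)\,d\xi+\nabla_x\cdot\!\int\! v\,\mathcal H(f)\,d\xi=0,\qquad
\partial_t\!\int\!\mathcal H(f)\,dx+\nabla_\xi\cdot\!\int\! F\,\mathcal H(f)\,dx=0, \tag{6}
$$
*and*
$$
\int\mathcal H(f(t))\,dz=\int\mathcal H(f(s))\,dz\qquad\text{for all }0\le s\le t<T. \tag{7}
$$

The condition $\mathcal H(0)=0$ is only a normalization. If an entropy from [2] has $\mathcal H(0)>0$, then both sides of (7) are $+\infty$, and (6) has a meaning only after the constant $\mathcal H(0)$ is subtracted.

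The Theorem applies to every DiPerna–Lions solution. It therefore contains [2, Theorem 2] for all admissible exponents, as well as the endpoint statement of [13]. To my knowledge, both the proof and the removal of hypothesis (4) are new.

Apart from basic real analysis, we use one textbook fact [15, Chapter V, §3]:
$$
(1-\Delta)^{-1}:L^r(\mathbb R^3)\to W^{2,r}(\mathbb R^3)\ \text{ is bounded for }1<r<\infty. \tag{8}
$$

### The idea and its sources

The argument of [8] works when the separation of two particles at distance $\varepsilon$ changes at a rate $O(\varepsilon)$ on average. For a force in $L^2$, this fails for the relative momentum $\xi'-\xi$. However, Maxwell's equations give $F=SG+K$, where $G$ and $K$ both have a full derivative in $x$. The corrected relative momentum
$$
\xi'-\xi-\big(G(t,x',\xi)-G(t,x,\xi)\big)
$$
then does change at a rate $O(\varepsilon)$. We mollify in this variable and follow [8].

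The decomposition of $F$ rests on the fact that particles are slower than light. This mechanism goes back to Glassey and Strauss [10] and is used in [4, 5, 11, 12]. In particular, Bouchut, Golse and Pallard [5] combine the wave and transport operators into an elliptic one, and the Lemma below is a variant of that device. Adapting the mollifier to the vector field is an idea of [3, 1]. Our correction is analogous to passing to the canonical momentum.

## 2. Decomposition of the force

**Lemma.** *Under (1) and (3), there are vector fields $G$ and $K$ on $(0,T)\times\mathbb R^6$ such that $F=SG+K$ in distributions and*
$$
G,\ \nabla_xG,\ \nabla_x\nabla_\xi G\in L^\infty(0,T;L^2_{\rm loc}(\mathbb R^6)),\qquad K,\ \nabla_xK\in L^\infty(0,T;L^1_{\rm loc}(\mathbb R^6)).
$$

*Proof.* Fix $\xi$, so that all the operators below have constant coefficients and commute. Write $\nabla=\nabla_x$ and $\widetilde\nabla=\nabla-v\,(v\cdot\nabla)$. We have
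$$
\nabla\times(v\times B)=-(v\cdot\nabla)B,\qquad \nabla\cdot(v\times B)=-v\cdot(\nabla\times B),\qquad v\cdot F=v\cdot E .
$$
Hence (1) gives
$$
\nabla\times F=-SB,\qquad \widetilde\nabla\cdot F=\rho-v\cdot j-S(v\cdot E).
$$
Insert these into the identity $\widetilde\nabla\times(\nabla\times F)=\nabla(\widetilde\nabla\cdot F)-(\widetilde\nabla\cdot\nabla)F$. With $L=1-\widetilde\nabla\cdot\nabla$, we get
$$
LF=S\big[\nabla(v\cdot E)-\widetilde\nabla\times B\big]+F-\nabla(\rho-v\cdot j).
$$
The symbol of $L$ is $1+|k|^2-(v\cdot k)^2\ge1+|k|^2/\gamma^2$. So $L$ is invertible, and $F=SG+K$ with
$$
G=L^{-1}\big[\nabla(v\cdot E)-\widetilde\nabla\times B\big],\qquad K=L^{-1}F-\nabla L^{-1}(\rho-v\cdot j).
$$

The following bounds are uniform for a.e. $t$ and for $\xi$ in bounded sets. The field $G$ is obtained from $(E,B)$ by a Fourier multiplier $m(k,\xi)$ with $|m|+|\nabla_\xi m|\le C(1+|k|)^{-1}$. By Plancherel's theorem, $G$ and $\nabla_\xi G$ are bounded in $H^1_x$. Dilating $x$ by the factor $\gamma$ in the direction of $v$ turns $L$ into $1-\Delta$. By (8) and (3), $K$ is therefore bounded in $H^2_x+W^{1,4/3}_x$. ∎

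## 3. Proof of part (a)

Fix $\tau$ and $\psi$ as in (2), and a ball $U\subset\mathbb R^6$ with $\operatorname{supp}\psi\subset[0,\tau]\times U$. Let $U'$ be the concentric ball whose radius is larger by $1$. We use auxiliary variables $y,w\in\mathbb R^3$ and the sets
$$
\Omega=U\times\{|y|<1\}\times\{|w|<1\},\qquad Q=(0,\tau)\times\Omega,\qquad V=(0,\tau)\times U'.
$$
Constants $C$ do not depend on $\varepsilon\in(0,1)$. Define the difference quotient
$$
\delta_\varepsilon u(t,z,y)=\frac{u(t,x+\varepsilon y,\xi)-u(t,x,\xi)}{\varepsilon}.
$$
If $\nabla_xu$ is locally integrable, then $\delta_\varepsilon u=\int_0^1(y\cdot\nabla_x)u(t,x+s\varepsilon y,\xi)\,ds$. Since translations are continuous in $L^r$ for $r=1,2$, we have, as $\varepsilon\to0$,
$$
\nabla_xu_\varepsilon\to\nabla_xu\ \text{ in }L^r(V)\quad\Longrightarrow\quad\delta_\varepsilon u_\varepsilon\to(y\cdot\nabla_x)u\ \text{ in }L^r(Q). \tag{9}
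$$

### Step 1. The mollifier

We first smooth $G$, so that our kernel will be an admissible test function. Let $G_\varepsilon$ be a standard mollification of $G$ in $(t,z)$. We average over later times only, so that $G_\varepsilon$ is smooth on $[0,\tau]\times\mathbb R^6$. Both $\nabla_xG$ and $\partial_tG=F-K-(v\cdot\nabla_x)G$ lie in $L^\infty(0,T;L^1_{\rm loc})$. We can therefore let the mollification radius tend to $0$ so fast that
$$
\|SG_\varepsilon-SG\|_{L^1(V)}\le\varepsilon^2. \tag{10}
$$
By the Lemma, we also have
$$
\nabla_xG_\varepsilon\to\nabla_xG,\quad \nabla_x\nabla_\xi G_\varepsilon\to\nabla_x\nabla_\xi G\ \text{ in }L^2(V),\qquad
\sup_{0\le t\le\tau}\|\nabla_xG_\varepsilon(t)\|_{L^2(U')}\le C. \tag{11}
$$

For two points $z=(x,\xi)$ and $z'=(x',\xi')$, put
$$
y=\frac{x'-x}{\varepsilon},\qquad w=\frac{\xi'-\xi-G_\varepsilon(t,x',\xi)+G_\varepsilon(t,x,\xi)}{\varepsilon}. \tag{12}
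$$
Both copies of $G_\varepsilon$ are evaluated at the same momentum $\xi$. Thus, for fixed $(t,z)$, the change of variables $z'\mapsto(y,w)$ is triangular. Its inverse is
$$
z'=z+\varepsilon\,(y,\ w+a_\varepsilon),\qquad a_\varepsilon:=\delta_\varepsilon G_\varepsilon(t,z,y),
$$
and $dz'=\varepsilon^6\,dy\,dw$.

Choose a smooth $\chi\ge0$ with integral $1$ and compact support in $\{|y|<1\}\times\{|w|<1\}$. Define
$$
\kappa_\varepsilon(t,z,z')=\varepsilon^{-6}\chi(y,w),\qquad f_\varepsilon(t,z)=\int\kappa_\varepsilon(t,z,z')f(t,z')\,dz'.
$$
Then $\int\kappa_\varepsilon\,dz'=1$, so $|f_\varepsilon|\le\|f\|_\infty$.

### Step 2. The increments of $f$ tend to zero

Regard $d_\varepsilon=f(t,z')-f(t,z)$ as a function of $(t,z,y,w)$. It is bounded by $2\|f\|_\infty$.

Fix any $t\in[0,\tau]$. By (11), $\|a_\varepsilon(t)\|_{L^2(\Omega)}\le C$. Hence the part of $\Omega$ where $|a_\varepsilon|>M$ has measure at most $CM^{-2}$. On the remaining part we substitute $u=w+a_\varepsilon$, which is a translation in $w$ because $a_\varepsilon$ does not depend on $w$. This gives
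$$
\|d_\varepsilon(t)\|_{L^1(\Omega)}\le CM^{-2}+\int_{|y|<1}\int_{|u|<M+1}\big\|f(t,\cdot+\varepsilon(y,u))-f(t,\cdot)\big\|_{L^1(U)}\,du\,dy .
$$
Letting $\varepsilon\to0$ and then $M\to\infty$ shows that $d_\varepsilon(t)\to0$ in $L^1(\Omega)$. Since $d_\varepsilon$ is uniformly bounded and $f_\varepsilon-f=\iint\chi\, d_\varepsilon\,dy\,dw$, it follows that
$$
d_\varepsilon\to0\ \text{ in }L^1(Q),\qquad f_\varepsilon(t)\to f(t)\ \text{ in }L^1(U)\ \text{ for every }t\in[0,\tau]. \tag{13}
$$

### Step 3. The commutator tends to zero

Let
$$
\mathbf D=\partial_t+b(t,z)\cdot\nabla_z+b(t,z')\cdot\nabla_{z'}
$$
be the derivative along the motion of both particles. For fixed $z$, the kernel $\kappa_\varepsilon$ is smooth and compactly supported in $(t,z')\in[0,\tau]\times\mathbb R^6$. We compute $\partial_tf_\varepsilon$ by using it as a test function in (2), and $\nabla_zf_\varepsilon$ by differentiating under the integral. This shows that $f_\varepsilon$ is locally Lipschitz on $[0,\tau]\times\mathbb R^6$, with
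$$
Df_\varepsilon=\int(\mathbf D\kappa_\varepsilon)\,f(t,z')\,dz'\quad\text{a.e.}
$$
The same formula for the constant solution $1$ gives $\int\mathbf D\kappa_\varepsilon\,dz'=0$. We may therefore replace $f(t,z')$ by $d_\varepsilon$, and obtain
$$
Df_\varepsilon=\iint\big(\nabla_y\chi\cdot\mathbf Dy+\nabla_w\chi\cdot\mathbf Dw\big)\,d_\varepsilon\,dy\,dw. \tag{14}
$$

We now compute $\mathbf Dy$ and $\mathbf Dw$ from (12), writing $v'=v(\xi')$ and omitting $t$. For $|w|<1$,
$$
\mathbf Dy=\frac{v'-v}{\varepsilon},\qquad |\mathbf Dy|\le\frac{|\xi'-\xi|}{\varepsilon}\le1+|a_\varepsilon|.
$$
Next,
$$
\begin{aligned}
\mathbf D(\xi'-\xi)&=F(x',\xi)-F(x,\xi)+(v'-v)\times B(x'),\\
\mathbf D\big[G_\varepsilon(x',\xi)\big]&=(SG_\varepsilon)(x',\xi)+\big(F(x,\xi)\cdot\nabla_\xi\big)G_\varepsilon(x',\xi)+\big((v'-v)\cdot\nabla_{x'}\big)G_\varepsilon(x',\xi),\\
\mathbf D\big[G_\varepsilon(x,\xi)\big]&=(SG_\varepsilon)(x,\xi)+\big(F(x,\xi)\cdot\nabla_\xi\big)G_\varepsilon(x,\xi).
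\end{aligned}
$$
Combining these three lines gives
$$
\mathbf Dw=\delta_\varepsilon(F-SG_\varepsilon)-\sum_{i=1}^3F_i(x,\xi)\,\delta_\varepsilon\partial_{\xi_i}G_\varepsilon+\mathbf Dy\times B(x')-(\mathbf Dy\cdot\nabla_{x'})G_\varepsilon(x',\xi).
$$
Hence $|\mathbf Dy|+|\mathbf Dw|\le h_\varepsilon$ on $Q$, where
$$
h_\varepsilon=|\delta_\varepsilon(F-SG_\varepsilon)|+|F|\,|\delta_\varepsilon\nabla_\xi G_\varepsilon|+\big(1+|\delta_\varepsilon G_\varepsilon|\big)\big(1+|B(x+\varepsilon y)|+|\nabla_xG_\varepsilon(x+\varepsilon y,\xi)|\big).
$$

Each of these three terms converges in $L^1(Q)$:

- In the first, $F-SG_\varepsilon=K+(SG-SG_\varepsilon)$ by the Lemma. Here $\delta_\varepsilon K$ converges in $L^1(Q)$ by (9), and $\|\delta_\varepsilon(SG-SG_\varepsilon)\|_{L^1(Q)}\le C\varepsilon$ by (10).
- The second and third are each a product of two factors that converge in $L^2(Q)$, by (3), (9), (11) and the continuity of translations.

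So $h_\varepsilon$ converges in $L^1(Q)$ to some $h\ge0$, and (14) yields
$$
\|Df_\varepsilon\|_{L^1((0,\tau)\times U)}\le C\int_Qh_\varepsilon|d_\varepsilon|\le C\|h_\varepsilon-h\|_{L^1(Q)}+C\int_Qh\,|d_\varepsilon|\longrightarrow0. \tag{15}
$$
The last integral tends to zero by dominated convergence, because $d_\varepsilon$ is uniformly bounded and tends to zero in measure by (13).

### Step 4. The chain rule

Since $f_\varepsilon$ is locally Lipschitz and $b$ is divergence-free,
$$
\Big[\int\mathcal H(f_\varepsilon)\psi\,dz\Big]_{t=0}^{t=\tau}=\int_0^\tau\!\!\int\Big(\mathcal H(f_\varepsilon)\,D\psi+\psi\,\mathcal H'(f_\varepsilon)\,Df_\varepsilon\Big)\,dz\,dt .
$$
The functions $f_\varepsilon$ are uniformly bounded and $D\psi$ is integrable. By (13) and (15), letting $\varepsilon\to0$ gives (2) for $\mathcal H(f)$. ∎

## 4. Proof of part (b)

We have $|\mathcal H(f)|\le C|f|$. By weak continuity and lower semicontinuity of the norm, $f(t)\in L^1(\mathbb R^6)$ for every $t$.

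Take $\theta\in C_c^\infty(\mathbb R^3)$ equal to $1$ on the unit ball and supported in the ball of radius $2$. Let $\Lambda\in C_c^\infty((0,T)\times\mathbb R^3)$. By part (a), we may apply (2) to $\mathcal H(f)$ with each of the test functions
$$
\Lambda(t,x)\,\theta(\xi/R),\qquad \Lambda(t,\xi)\,\theta(x/R),\qquad \theta(x/R)\,\theta(\xi/R).
$$

Let $R\to\infty$. A term in which $\theta(x/R)$ is differentiated is $O(1/R)$, since $|v|\le1$. A term in which $\theta(\xi/R)$ is differentiated is supported in $A_R=(0,T)\times\mathbb R^3\times\{R\le|\xi|\le2R\}$. We have $\|F\|_{L^2(A_R)}\le CR^{3/2}$, and $f^2\le C\gamma|f|/R$ on $A_R$. Such a term is therefore at most
$$
\frac CR\,\|F\|_{L^2(A_R)}\|f\|_{L^2(A_R)}\le C\Big(\int_{A_R}\gamma|f|\Big)^{1/2}\longrightarrow0 .
$$
The remaining terms converge by dominated convergence. Indeed $f$ is integrable, and by Cauchy–Schwarz so is $Ff$ on any set where $\xi$ is bounded. The first two test functions give (6), and the third gives (7). ∎

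## 5. Remarks

**Two consequences.** Take $\mathcal H(s)=s^2$ in (7). Together with weak continuity, this shows that every DiPerna–Lions solution satisfies $f\in C([0,T);L^2(\mathbb R^6))$. Also, the Theorem does not require $f$ to be nonnegative or to generate $\rho$ and $j$, so it applies to the difference of two solutions. Hence, for a given field satisfying (1) and (3), a bounded solution with $\gamma f\in L^\infty(0,T;L^1)$ is determined by its initial value.

**Comparison with the earlier proofs.** The proofs in [2, 13] mollify $f$ at three scales, estimate the streaming, electric and magnetic commutators in fractional norms, and then optimize the scales. In the arXiv versions, these estimates ([2, Lemma 2] and [13, §3]) use the inequality
$$
\|f\|_{W^{\alpha,p}(\mathbb R^3_x;\,W^{\alpha,p}(\mathbb R^3_\xi))}\le C\|f\|_{W^{\alpha,p}(\mathbb R^6)} .
$$
This inequality fails in general. For a bump function $\phi$ and $f=\phi(x)\phi(\xi)\cos(Nx_1)\cos(N\xi_1)$, the two sides have orders $N^{2\alpha}$ and $N^{\alpha}$.

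One can avoid it by integrating the commutator by parts, as in [6, 9], so that the two increments fall on two different copies of $f$. But Hölder's inequality then gives the threshold in (4) only when $2/p+1/q\le1$. This excludes the case $p=q=2$ used in [2, Corollary 1]. The proof above needs neither device, and it establishes the statements of [2, Theorem 2] and [13] in full.

**Scope.** The Lemma uses Maxwell's equations and $|v|<1$. We make no claim about arbitrary external forces or the nonrelativistic Vlasov–Maxwell system, which are mentioned in remarks of [2]. Conservation of energy, the subject of the separate result [2, Theorem 3], is not treated here.
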